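\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.7cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\FS}{\mathrm{FS}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\DD}{\mathscr{D}}
\newcommand{\wu}{\widetilde{u}}
\newcommand{\wT}{\widetilde{\Theta}}
\newcommand{\dm}{\,d\mu}

\begin{document}

\title[Failure of instantaneous smoothing for the Calabi flow]
{The biharmonic heat operator on a shrinking soliton and failure of instantaneous smoothing for the Calabi flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
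We disprove Chen's conjecture that the Calabi flow can be started from every $C^{1,1}$ K\"ahler potential and becomes smooth at once. In each complex dimension at least ten we give two counterexamples. One is a K\"ahler metric uniformly equivalent to a smooth one. The other is a $C^\infty$ semipositive form. We start from the shrinking soliton on $\mathbb{C}^{10}$ recently found by OpenAI. Mapping properties of its biharmonic heat operator, a new a priori estimate for radial weak flows and a fixed point argument then produce singular times that accumulate at zero.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper we construct K\"ahler potentials of class $C^{1,1}$ from which no smooth Calabi flow emanates. On a compact K\"ahler manifold $(M,\omega)$ the Calabi flow \cite{Cal} is the fourth order equation
\begin{equation}\label{calabi}
\partial_t\varphi=S(\omega_\varphi)-\underline S,\qquad
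\omega_\varphi=\omega+i\partial\bar\partial\varphi>0,
\end{equation}
where $S=\operatorname{tr}\operatorname{Ric}$ is the scalar curvature and $\underline S$ its average. X.~X.~Chen made two conjectures about its solvability, recorded in \cite[Conjectures 1.1 and 1.2]{HZ}. The first predicts long time existence for smooth data. The second predicts that every $C^{1,1}$ K\"ahler potential is the initial value of a short time solution which is smooth for $t>0$. We are concerned with the second one.
\medskip

Short time existence was obtained by Chen and He \cite{CH} for $C^{3,\alpha}$ potentials, and by He \cite{He} in a $C^{2,\alpha}$ setting. The strongest general result known to us is due to He and Zeng \cite{HZ}. Using the biharmonic heat kernel, they prove the conjecture for metrics that are $L^\infty$-close to a smooth metric, within a dimensional constant, and hence for continuous positive metrics. Huang \cite{Hua} obtained smoothing for a class of weak metrics on two-dimensional complex tori. For the K\"ahler--Ricci flow, smoothing holds for all bounded potentials, see \cite{GZ}. Our examples show that neither the smallness nor the positivity in the theorems of \cite{HZ} can be dropped.
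\medskip

The first conjecture was recently disproved by OpenAI \cite{OAI}, who construct a $U(10)$-invariant shrinking soliton on $\mathbb{C}^{10}$ and a singular flow on $\CP^{10}$ modelled on it. That flow is smooth for a short time, so it is consistent with the second conjecture. The existence of the soliton, quoted in Theorem \ref{soliton}, is the only non-standard result that we take as given. Its proof in the preprint \cite{OAI} uses a certified computation, which we do not repeat.
\medskip

We insert infinitely many copies of the soliton at one point, at scales tending to zero. Two difficulties arise which have no counterpart in \cite{OAI}. First, no stability of the soliton is available, so all the copies have to be tuned simultaneously. Second, each copy must become singular after infinitely many other singularities have occurred at its centre, and we have no description of the flow past a singularity. Hence we need a perturbation theory for the soliton that applies to weak flows and requires no pointwise control of the metric.
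\medskip

Our scheme has a parallel in Vertman's work \cite{Ver} on the biharmonic heat operator on edge manifolds. There, the singular locus in space-time is blown up with $t^{1/4}$ as a length. The equation on the resulting front face is a homogeneous model equation, and mapping properties derived from this model feed a fixed point argument. We perform such a blowup backwards in time at each singular time. The model is now the linearized flow on the soliton, and weighted $L^2$ estimates take the place of kernel expansions. The model continues to govern weak flows for two reasons. The nonlinear remainder is bounded by the dissipation of the $L^2$ distance. Moreover, a new a priori estimate, Proposition \ref{slope}, persists through singularities and prevents concentration in $L^2$ at the centre.
\medskip

Several ideas are borrowed. Tuning finitely many unstable modes is a standard way to realize a self-similar singularity, see \cite{CRS}, \cite{Sto} and \cite{OAI}; the last paper also splits the linearized evolution into a damped and a compact part. Superposition of rescaled bad solutions is familiar from ill-posedness theory, see for instance \cite{BL}. The indirect comparison with a linear equation in Section \ref{sec-compare} follows the practice of partial regularity theory, as in \cite{Eva}. We make no claim about dimensions below ten, where we know of no such soliton.

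\section{Preliminaries and statement of the main results}

\subsection{Calabi flow and radial metrics}

Let $d_2$ be the Mabuchi $L^2$ distance. It extends to continuous $\omega$-plurisubharmonic functions and is bounded by a multiple of the uniform distance \cite{Gue}.

\begin{defn}\label{def-flow}
A \emph{smooth Calabi flow from $\varphi_0$} is a solution $\varphi\in C^\infty((0,T)\times M)$ of \eqref{calabi}, for some $T>0$, such that $d_2(\varphi(t),\varphi_0)\to0$ as $t\to0$.
\end{defn}

This includes every solution that attains $\varphi_0$ uniformly, in particular those of \cite{HZ}. The $d_2$-distance between two smooth solutions is non-increasing, see \cite{CC}, \cite{Str} and \cite[Section 6]{BDL}.
\medskip

Throughout, $n=10$, $o$ is the origin of $\mathbb{C}^n\subset\CP^n$, and $d\mu=x^{n-1}dx$. We fix a smooth cutoff $\chi:[0,\infty)\to[0,1]$, equal to $1$ on $[0,1]$ and supported in $[0,2)$. Primes denote spatial derivatives.

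We recall the momentum description of radial metrics, see \cite{Abr}, \cite{Gue} and \cite[Section 2]{OAI}. For a continuous $U(n)$-invariant $\omega_{\FS}$-plurisubharmonic function $\varphi$ put
\[
\Phi(\rho)=\log(1+e^\rho)+\varphi,\quad \rho=\log|z|^2,\qquad
u(x)=\sup_\rho\,(x\rho-\Phi(\rho)),\quad 0<x<1 .
\]
Up to a constant factor, $d_2$ becomes the $L^2(\mu)$ distance between the functions $u$. Write $\Theta=1/u''$ and $Z=x^{n-1}\Theta$. At the points with $\log|z|^2=u'(x)$, the Euclidean eigenvalues of $\omega_\varphi$ are $x/|z|^2$ and $\Theta/|z|^2$. If $\omega_\varphi$ is a smooth K\"ahler metric, then $\Theta\in C^\infty[0,1]$ vanishes at $0$ and $1$ with slopes $1$ and $-1$. The scalar curvature is
\begin{equation}\label{scal}
S(u)=\frac{n(n-1)}{x}-x^{1-n}Z''
=-\frac1x\,(x\partial_x+n)(x\partial_x+n-1)\Big(\frac1{xu''}-1\Big).
\end{equation}
After subtracting $n(n+1)t$ from $u$, equation \eqref{calabi} reads
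\begin{equation}\label{flow}
\partial_tu=-S(u).
\end{equation}
This equation is invariant under addition of affine functions of $x$, and under the scaling
\begin{equation}\label{scaling}
u(x,t)\mapsto\lambda^{-1}u(\lambda x,\lambda^2t).
\end{equation}

\subsection{The soliton and the parabolic blowup}

The following is contained in the theorem ``Shrinking profile'' of \cite[Section 3]{OAI}.

\begin{thm}[\cite{OAI}]\label{soliton}
There are $c>0$ and $G\in C^\infty[0,\infty)$, bounded above and below by positive constants, with $G(0)=1$ and $G'(0)<0$, such that, with $D=y\partial_y$,
\begin{equation}\label{profile}
(D-1)(D+9)(D+10)(G-1)=\frac{y^2}{2}\Big(\frac1G-\frac1c\Big).
\end{equation}
Moreover $\partial_y^j(G-c)=O(y^{-2-j})$ as $y\to\infty$, for every $j\ge0$.
\end{thm}

For $t<1$ put $\Theta_G(x,t)=xG(x/\sqrt{1-t})$, and let $S_G$ be the corresponding scalar curvature \eqref{scal}. Applying $D-2$ to \eqref{profile}, and using that $D^j(G-1)=O(\min(1,y))$, we find
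\begin{equation}\label{soliton-eq}
\partial_t\frac1{\Theta_G}=-S_G'',\qquad |S_G|\le\frac{C}{x+\sqrt{1-t}} .
\end{equation}
On the soliton, $x$ is comparable to the squared distance from $o$. Thus $y=x/\sqrt{t_*-t}$ is a coordinate on the front face of the blowup of $(o,t_*)$ in which $(t_*-t)^{1/4}$ counts as a length.

\begin{defn}
A solution of \eqref{flow} \emph{concentrates at time $t_*>0$} if, for some sequence $r_j\downarrow0$,
\[
r_j\,u''(r_jy,\,t_*-r_j^2)\longrightarrow\frac1{yG(y)}
\quad\text{in distributions on }(0,\infty).
\]
\end{defn}

A flow of K\"ahler metrics which is smooth near time $t_*$ does not concentrate at $t_*$. Indeed, in that case $u''=1/x+O(1)$ uniformly near $(0,t_*)$, so the limit is $1/y$, whereas $G\not\equiv1$.

\subsection{Statement of the main results}

In Section \ref{sec-weak} we solve \eqref{flow} for all times by a contraction semigroup in $L^2(\mu)$. We call its trajectories \emph{weak flows}. Our first result concerns their singular times.

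\begin{thm}\label{main1}
For each of the following two properties there is a $U(10)$-invariant potential $\varphi_0$ on $\CP^{10}$ which has that property, defines a smooth K\"ahler metric away from $o$, and whose weak flow concentrates at a sequence of times decreasing to zero.
\begin{enumerate}
\item[(i)] $\varphi_0\in C^{1,1}(\CP^{10})$ and $C^{-1}\omega_{\FS}\le\omega_{\varphi_0}\le C\omega_{\FS}$ for some $C>0$.
\item[(ii)] $\varphi_0\in C^\infty(\CP^{10})$, and $\omega_{\varphi_0}\ge0$ vanishes to infinite order at $o$.
\end{enumerate}
\end{thm}

As a consequence there is no smooth solution at all, invariant or not.

\begin{cor}\label{main2}
Let $\varphi_0$ be either of these potentials. Let $Y$ be a point, or a compact K\"ahler manifold with a transitive group of holomorphic isometries. Then there is no smooth Calabi flow on $\CP^{10}\times Y$ from the pullback of $\varphi_0$. In particular, Chen's conjecture on $C^{1,1}$ initial data fails in every complex dimension at least ten.
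\end{cor}

\section{The biharmonic heat operator on the model soliton}\label{sec-model}

\subsection{The model equation}

The linearization of \eqref{flow} at the soliton is
\begin{equation}\label{model}
\partial_sF+y^{1-n}\big(y^{n-1}\Theta_G(y,s)^2F''\big)''=0,\qquad y>0,\quad 0\le s<1 .
\end{equation}
For $G\equiv1$ the spatial operator would be $(y\partial_y^2+n\partial_y)^2$, the radial bi-Laplacian of $\mathbb{C}^n$. We work in the spaces
\[
H=L^2\big((0,\infty),\max(1,y)^{-n-4}d\mu\big),\qquad V=\{F\in H\mid yF''\in H\}.
\]
We use Hardy's inequality in the form
\begin{equation}\label{hardy}
\int_0^1\big(F'^2+y^{-2}F^2\big)\dm\le C\int_0^1(yF'')^2\dm\qquad\text{if }F(1)=F'(1)=0 .
\end{equation}
Interpolation on dyadic intervals gives $\|F'\mathbf 1_{y\ge1}\|_H\le\varepsilon\|yF''\|_H+C_\varepsilon\|F\|_H$. Hence $\|F'\|_H+\|F/y\|_H\le C\|F\|_V$, and cutting off at both ends shows that $C_c^\infty(0,\infty)$ is dense in $V$.

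Let $\eta$ be a smooth positive weight, constant on $(0,1]$ and equal to $y^{-n-4}$ for $y\ge2$. Since $\Theta_G$ is comparable to $y$, the forms $\int\Theta_G^2F''(\eta\xi)''\dm$ are bounded on $V$ and satisfy G\aa rding's inequality, uniformly in $s$. By Lions' theorem \cite[Chapter 3]{LM}, each $F_0\in H$ is the initial value of a unique distributional solution $F(s)=U(s)F_0$ of \eqref{model} in $L^2(ds;V)$. It is continuous in $H$, and
\[
\sup_s\|F(s)\|_H^2+\int_0^1\|F(s)\|_V^2\,ds\le C\|F_0\|_H^2 .
\]
It also satisfies the local energy identity
\begin{equation}\label{lin-energy}
\frac12\int\chi F^2\dm\,\Big|_{s_0}^{s_1}
=-\int_{s_0}^{s_1}\!\!\int\Big(\chi(\Theta_GF'')^2+\Theta_G^2F''(2\chi'F'+\chi''F)\Big)\dm\,ds .
\end{equation}

\subsection{Mapping properties}

\begin{lemma}\label{compact}
For $0<s_1<1$ the map $U(s_1):H\to L^2((0,1),\mu)$ is compact.
\end{lemma}

\begin{proof}
Let $F_i$ be solutions with $F_i(0)\rightharpoonup0$. They are bounded in $L^2(ds;V)$, and $F_i(s)\rightharpoonup0$ boundedly in $H$ for every $s$. By \eqref{hardy} and Rellich's theorem, restriction maps $V$ compactly into $L^2((0,2),\mu)\cap W^{1,2}(1,2)$. By Ehrling's inequality and dominated convergence, $F_i\to0$ in $L^2(ds)$ with values in that space. Now drop the non-positive term in \eqref{lin-energy} and average over $s_0\in(0,s_1)$. This gives $\int\chi F_i(s_1)^2\dm\to0$.
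\end{proof}

For $0<\sigma<1$ define
\[
(T_\sigma F)(y)=\sigma^{-1}\big(U(1-\sigma^2)F\big)(\sigma y).
\]
The coefficient of \eqref{model} is homogeneous: $\Theta_G(\sigma y,1-\sigma^2+\sigma^2s)=\sigma\Theta_G(y,s)$. By uniqueness, $T_\sigma T_{\sigma'}=T_{\sigma\sigma'}$. A change of variables shows that
\begin{equation}\label{rescale-norm}
\|\sigma^{-1}F(\sigma\,\cdot)\|_H^2=\sigma^2\!\int F^2\max(\sigma,y)^{-n-4}\dm
\le\sigma^{-n-2}\!\int_0^1F^2\dm+\sigma^2\|F\|_H^2 .
\end{equation}
From now on $\sigma$ is a negative power of two.

\begin{prop}\label{split}
There are $\kappa\in(0,1)$ and a bounded projection $\Pi_+$ of $H$ onto a finite-dimensional subspace $H_+$ with the following properties. Each $T_\sigma$ commutes with $\Pi_+$ and is invertible on $H_+$. With $\Pi_-=1-\Pi_+$,
\[
\|\sigma^{-\kappa}T_\sigma\Pi_-\|\to0\quad\text{and}\quad\|\sigma^{\kappa}T_\sigma^{-1}\Pi_+\|\to0\qquad\text{as }\sigma\to0 .
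\]
\end{prop}

\begin{proof}
Split $U(1-\sigma^2)F$ at $y=1$. By Lemma \ref{compact} and \eqref{rescale-norm}, $T_\sigma$ is the sum of a compact operator and an operator of norm at most $C\sigma$. Since $T_{2^{-\ell}}=T_{1/2}^\ell$, the essential spectral radius of $T_{1/2}$ is at most $1/2$. Choose $\kappa\in(0,1)$ such that the circle of radius $2^{-\kappa}$ misses the spectrum, and let $\Pi_+$ be the Riesz projection for its exterior. The limits follow from the spectral radius formula.
\end{proof}

\section{The radial weak flow}\label{sec-weak}

\subsection{Construction of the flow}

In view of \eqref{scaling} we work on an arbitrary interval $(0,L)$. Put $\HH=L^2((0,L),\mu)$. Let $\DD_L$ be the set of $u\in\HH\cap C^2(0,L)$ with $u''>0$ such that $Z\in W^{2,1}(0,L)$ and
\begin{equation}\label{bc}
x^{1-n}Z''\in\HH,\qquad Z(0)=Z'(0)=Z(L)=0,\qquad Z'(L)=-L^{n-1}.
\end{equation}
Then $S$ maps $\DD_L$ to $\HH$, and $\DD_1$ contains the functions $u$ of all smooth invariant metrics. For $u,\wu\in\DD_L$ we write
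\[
f=u-\wu,\qquad q=\frac{\wT-\Theta}{(\Theta\wT)^{1/2}} .
\]
If $\wT/\Theta=e^{2\vartheta}$, then $q=2\sinh\vartheta$, $\wT f''=e^{\vartheta}q$ and $1-\Theta/\wT=e^{-\vartheta}q$. Since $|e^{\pm\vartheta}-1|\le|q|$, we obtain, without any smallness assumption,
\begin{equation}\label{quadratic}
|\wT f''-q|\le q^2,\qquad |1-\Theta/\wT-q|\le q^2 .
\end{equation}

\begin{lemma}\label{parts}
If $\eta\ge0$ is smooth and is constant near $0$ and near $L$, then
\[
\int\big(S(u)-S(\wu)\big)\eta f\dm=\int\eta q^2\dm+\int(\wT-\Theta)(2\eta'f'+\eta''f)\dm .
\]
\end{lemma}

\begin{proof}
The left side is $\int(\widetilde Z-Z)''\eta f\,dx$. Integrate by parts twice and use $(\wT-\Theta)f''=q^2$. As $x\to0$, \eqref{bc} and the Cauchy--Schwarz inequality give $(\widetilde Z-Z)'=o(x^{n/2})$ and $\widetilde Z-Z=o(x^{1+n/2})$. A convex function in $\HH$ satisfies $|u|+x|u'|=O(x^{-n/2})$. So the boundary terms at $0$ vanish. At $L$ the same argument applies with $L-x$ in place of $x$ and $1$ in place of $n$.
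\end{proof}

\begin{prop}
The operator $S$ with domain $\DD_L$ is maximal monotone in $\HH$.
\end{prop}

\begin{proof}
Monotonicity is Lemma \ref{parts} with $\eta=1$. Given $v\in\HH$ and $\tau>0$, we have to solve $u+\tau S(u)=v$. For $Z\ge0$ satisfying \eqref{bc} put
\[
u_Z=v-\tau\Big(\frac{n(n-1)}x-x^{1-n}Z''\Big),\qquad
\mathcal J(Z)=\frac1{2\tau}\|u_Z\|_{\HH}^2-\int\log Z\dm .
\]
This functional is finite at $Z=x^n(1-x/L)$. It is coercive because $\sup Z\le C\|x^{1-n}Z''\|_{\HH}$, and it is weakly lower semicontinuous by Fatou's lemma. Let $Z$ be a minimizer. Varying in the direction of $0\le\xi\in C_c^\infty(0,L)$ gives $\int\xi Z^{-1}\dm\le\int u_Z\xi''dx$, by monotone convergence. Thus $1/Z$ is locally integrable. As $Z$ is $C^1$, it is positive on $(0,L)$. Variations of both signs are therefore allowed, and they give $u_Z''=x^{n-1}/Z$. So $u=u_Z$ is the required solution.
\end{proof}

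We now apply the theory of maximal monotone operators \cite[Chapters II--IV]{Bre}. For $u_0\in\DD_L$ there is a unique Lipschitz curve $u:[0,\infty)\to\HH$ with values in $\DD_L$ which starts at $u_0$ and solves \eqref{flow} for almost every $t$. This is the \emph{weak flow}. The map $u_0\mapsto u(t)$ is $1$-Lipschitz in $\HH$. The approximations $u_\tau(t)=(1+\tau S)^{-\lceil t/\tau\rceil}u_0$ converge to $u(t)$ in $\HH$ as $\tau\to0$, locally uniformly in $t$. Moreover $\|S(u_\tau(t))\|_{\HH}\le\|S(u_0)\|_{\HH}$, and hence $S(u_\tau(t))\rightharpoonup S(u(t))$.

\subsection{A logarithmic bound for the slope}

\begin{prop}\label{slope}
Let $u$ be a weak flow on $(0,L)$, with $L>2$. Suppose that
\[
\int_0^1x^ne^{-u_0'/2}dx\le K,\qquad\int_0^2u(t)^2\dm\le K\quad(0\le t<1).
\]
Then $|u'(x,t)|\le C(K)(1+|\log x|)$ for $0<x\le1$ and $0\le t<1$.
\end{prop}

\begin{proof}
By convexity, $|u'|\le C(K)$ on $[\frac12,1]$. Put $b=x^n\chi(2x)^2$ and $I(v)=\int be^{-v'/2}dx$. For convex $v$ and $x\le\frac12$ we have $x^{n+1}e^{-v'(x)/2}\le(n+1)I(v)$. Hence it suffices to prove $I(u(t))\le C(K)$. We also see that $v$ is bounded near $0$ whenever $I(v)<\infty$.
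\medskip

Consider one step $u=(1+\tau S)^{-1}v$, where $v\in\DD_L$ and $I(v)<\infty$. The convex function $u$ is bounded below, so $S(u)=(v-u)/\tau$ is bounded above near $0$. From
\begin{equation}\label{Z-formula}
Z(x)=x^n-\int_0^x(x-\xi)S(u)(\xi)\dm(\xi)
\end{equation}
we get $u''\le1/x+O(1)$. Thus $u$, and with it $S(u)$, is bounded near $0$. Using \eqref{Z-formula} again,
\[
Z=x^n+O(x^{n+1}),\qquad Z'=nx^{n-1}+O(x^n),\qquad u'=\log x+O(1).
\]
These expansions show that the integrations by parts below have no boundary terms.

Write $E=e^{-u'/2}$, so that $E'=-x^{n-1}E/(2Z)$. Convexity of the exponential gives
\[
I(u)-I(v)\le\frac12\int bE(v'-u')\,dx=-\frac\tau2\int(bE)'S(u)\,dx .
\]
Put $b_1=x^{1-n}b'$ and
\[
P=x^{1-n}(bE)'=E\Big(b_1-\frac b{2Z}\Big),\qquad A=\frac{Z'+\frac12x^{n-1}}{Z}.
\]
Differentiation gives $ZP'=E\,(b_1'Z-b'+\frac12bA)$. Substituting $Z'=ZA-\frac12x^{n-1}$, we obtain
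\begin{align*}
-\int(bE)'S(u)\,dx&=-\int P'Z'\,dx-n(n-1)\int\frac{bE}{x^2}\,dx\\
&=-\int ZP'A\,dx-(n-1)\big(n+\tfrac12\big)\int\frac{bE}{x^2}\,dx\\
&=\int E\Big(b'A-\frac b2A^2-(n-1)\big(n+\tfrac12\big)\frac b{x^2}+b_1''Z-b_1'x^{n-1}\Big)dx .
\end{align*}
In the last line the term $-\int Eb_1'Z'dx$ was integrated by parts. Now $b'A-\frac b2A^2\le b'^2/(2b)$, which is a bounded function. On $(0,\frac12]$ the function $b_1$ is constant and $b'^2/(2b)=\frac12n^2b/x^2$. Since $\frac12n^2<(n-1)(n+\frac12)$, the integrand is negative there. Therefore
\[
I(u)-I(v)\le C\tau\int_{1/2}^1E\,(1+Z)\,dx ,
\]
with $C$ depending only on $n$ and $\chi$.
\medskip

We sum this over the steps of $u_\tau$ and let $\tau\to0$. For each time, $u_\tau'\to u'$ locally uniformly by convexity, and $Z_\tau\to Z$ by \eqref{Z-formula}. Both are bounded on $[\frac12,1]$, uniformly for bounded times. Fatou's lemma and dominated convergence give, for the weak flow,
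\[
I(u(t))\le K+C(K)\int_{1/2}^1\int_0^t\big(1+Z(x,s)\big)\,ds\,dx .
\]
Finally, \eqref{flow} and \eqref{Z-formula} show that for $x\le1$
\[
\int_0^tZ(x,s)\,ds=tx^n+\int_0^x(x-\xi)\big(u(\xi,t)-u_0(\xi)\big)\dm(\xi)\le C(K).\qedhere
\]
\end{proof}

\section{A criterion for concentration}\label{sec-criterion}

In this section we show that a weak flow which starts $L^2$-close to the soliton concentrates at time $1$, provided that finitely many equations hold.

\subsection{Admissible pairs}

Let $\Lambda\ge1$, let $\delta>0$ be small and put $R=1/\delta$. Let $B\ge2R$ be a power of two and let $L>2B$. For $0<r\le1$ define
\[
W(x)=\begin{cases}x^{-n-4},&x\le1,\\ \min(x,B)^{-n-2},&x\ge1,\end{cases}
\qquad |f|_r^2=r^2\int_0^Lf^2\,W(\max(x,r))\dm .
\]
Functions on $(0,L)$ are extended by zero. Then $\|r^{-1}f(r\,\cdot)\|_H\le|f|_r$.

\begin{defn}\label{admissible}
A pair $u_*,u_0\in\DD_L$ is \emph{$(\Lambda,\delta)$-admissible} if
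\begin{enumerate}
\item[(a)] $xu_*''=1/G$ on $(0,2R]$, and $\Lambda^{-1}\le xu_*''\le\Lambda$ on $(0,2B]$;
\item[(b)] $\int_{2R}^LS(u_*)^2\,W\dm\le\delta^2$;
\item[(c)] $f_0=u_0-u_*$ satisfies $|f_0|_1\le\delta$ and $\int_0^1e^{-f_0'/2}\dm\le1$.
\end{enumerate}
\end{defn}

In the rest of this section, constants depend only on $\Lambda$ unless stated otherwise. We compare the weak flow $u$ from $u_0$ with the approximate solution
\[
\wu(x,t)=u_*(x)+\chi(x/R)\,w(x,t),\qquad w(x,t)=-\int_0^tS_G(x,s)\,ds,\qquad 0\le t<1 .
\]
By \eqref{soliton-eq}, $|w|\le C/(1+x)$ and $w''=\Theta_G(\cdot,t)^{-1}-\Theta_G(\cdot,0)^{-1}$. Thus $|\partial_x^jw|\le C_jx^{1-j}$ for $j\ge2$, and interpolation on unit intervals gives $|w'|\le C/x$ for $x\ge1$.

On $(0,R]$ we have $\wT=\Theta_G$. On $[R,2R]$ the function $x\wu''$ is a convex combination of two values of $1/G$, up to an error $O(1/R)$, and its first two $x\partial_x$-derivatives are bounded. For small $\delta$ it follows that $\wu(t)\in\DD_L$ and
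\begin{equation}\label{comparable}
C^{-1}\le x\wu''\le C\quad\text{on }(0,2B].
\end{equation}
The error $\psi=\partial_t\wu+S(\wu)$ vanishes on $(0,R]$, is $O(1/R)$ on $[R,2R]$ by \eqref{scal}, and equals $S(u_*)$ beyond $2R$. Hence $f=u-\wu$ satisfies
\begin{equation}\label{f-eq}
\partial_tf=-\big(S(u)-S(\wu)\big)-\psi,\qquad|\psi(t)|_r\le Cr\delta .
\end{equation}

\subsection{Energy estimates}

Put $g=|f'|+|f|/x$. By \eqref{comparable} and convexity of $u$ we have $f''\ge-C/x$ on $(0,2B]$. This has two scale invariant consequences. The first is that, uniformly for $x\le B$,
\begin{equation}\label{pointwise}
g(x)\to0\quad\text{as}\quad x^{-n-2}\int_{x/2}^{2x}f^2\dm\to0 .
\end{equation}
Indeed, if convex functions converge in $L^2$ to a smooth limit, then they converge in $C^1$ in the interior. The second is that, if $I=[x_0,2x_0]\subset(0,2B]$ and $g\le1$ on $I$, then
\begin{equation}\label{L1}
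\int_I|f''|\,dx\le C\Big(\int_Iq^2\,\frac{dx}x\Big)^{1/2}.
\end{equation}
To see this, let $N$ be the integral on the right. The left side is at most $C(\sqrt N+N)$ by \eqref{quadratic}. It is also at most $C$, because $f''\ge-C/x$ and $|f'|\le1$.

\begin{lemma}\label{energy}
There are $\gamma\in(0,1)$ and $C_0\ge1$ with the following property. Let $r\le1$ be a power of two and $t_0=1-r^2<t_1<1$. If $g\le\gamma$ on $[r,B]\times[t_0,t_1]$, then
\[
\sup_{t_0\le t\le t_1}|f(t)|_r^2+\int_{t_0}^{t_1}|q(t)|_r^2\,dt\le C_0^2\big(|f(t_0)|_r^2+r^6\delta^2\big).
\]
\end{lemma}

\begin{proof}
Choose a smooth weight $\eta$, uniformly comparable to $r^2W(\max(x,r))$, constant on $(0,r]$ and on $[B,L)$, and with $x|\eta'|+x^2|\eta''|\le C\eta$. By \eqref{quadratic} and \eqref{comparable}, the last integral in Lemma \ref{parts} is bounded in absolute value by
\[
C\int_r^B\eta\,(|q|+q^2)\,g\dm\le\frac14\int\eta q^2\dm+C\int_r^B\eta g^2\dm ,
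\]
if $\gamma$ is small. On each dyadic interval $I\subset[r,B]$ we combine \eqref{L1} with Ehrling's inequality for $W^{2,1}\Subset W^{1,2}\subset L^2$. For every $\varepsilon>0$ this gives
\[
\int_Ig^2\,\frac{dx}x\le\varepsilon\int_Iq^2\,\frac{dx}x+C_\varepsilon\int_I\frac{f^2}{x^2}\,\frac{dx}x .
\]
Since $\eta x^n$ is comparable to a constant on $I$, these inequalities can be summed with that weight. We also have $2|f\psi|\le r^{-2}f^2+r^2\psi^2$. With \eqref{f-eq} we arrive at
\[
\frac d{dt}\int\eta f^2\dm+\int\eta q^2\dm\le\frac C{r^2}\int\eta f^2\dm+Cr^4\delta^2
\]
for almost every $t$. As $t_1-t_0\le r^2$, Gronwall's inequality concludes the proof.
\end{proof}

Given $\sigma$, we put
\[
r_j=\sigma^j,\qquad t_j=1-r_j^2,\qquad a_j=\delta r_j^\kappa,\qquad F_j(y)=r_j^{-1}f(r_jy,t_j),
\]
and consider the condition
\begin{equation}\label{trapped}
|f(t_i)|_{r_i}\le a_i\qquad\text{for }i=0,\dots,j .
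\end{equation}
It holds for $j=0$ by Definition \ref{admissible} (c).

\begin{lemma}\label{persist}
Put $C_1=\sqrt2\,C_0$. If $\delta\le\delta_0(\Lambda,\sigma)$, then \eqref{trapped} implies that $g\le\gamma$ on $[r_j,B]\times[t_j,1)$ and that
\begin{equation}\label{bound}
\sup_{t_j\le t<1}|f(t)|_{r_j}^2+\int_{t_j}^1|q(t)|_{r_j}^2\,dt\le C_1^2a_j^2 .
\end{equation}
\end{lemma}

\begin{proof}
We use induction on $j$. Put $I_0=[1,B]$ and $I_j=[r_j,r_{j-1}]$ for $j\ge1$. Suppose that $t\ge t_j$ and $|f(t)|_{r_j}\le2C_1a_j$. For $x\in I_j$ the normalized integral in \eqref{pointwise} is then at most $C\sigma^{-2}\delta^2$. So $g\le\gamma$ on $I_j$ if $\delta_0$ is small, and by the induction hypothesis $g\le\gamma$ on all of $[r_j,B]$. Thus, as long as $|f(t)|_{r_j}\le2C_1a_j$, Lemma \ref{energy} improves this bound to $C_1a_j$. The claim follows by continuity in $t$.
\end{proof}

We can now apply Proposition \ref{slope}. Subtract the same affine function from $u_0$ and $u_*$ so that $u_*(1)=u_*'(1)=0$. This does not change $f$. On $(0,2]$ we then have $|u_*'-\log x|\le C$, $|\wu|\le C$ and $|\wu'|\le C(1+|\log x|)$. The hypotheses of Proposition \ref{slope} follow from Definition \ref{admissible} (c) and from \eqref{bound} with $j=0$. Therefore
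\begin{equation}\label{f-slope}
|f'(x,t)|\le C(1+|\log x|)\qquad\text{for }0<x\le1,\quad 0\le t<1 .
\end{equation}

\subsection{Comparison with the model}\label{sec-compare}

\begin{prop}\label{compare}
There is $C_2$, independent of $\sigma$, such that for $\delta\le\delta_0(\Lambda,\sigma)$ condition \eqref{trapped} implies
\[
\|F_{j+1}-T_\sigma F_j\|_H\le C_2\,\sigma a_j .
\]
\end{prop}

\begin{proof}
Write $r=r_j$, $a=a_j$ and $s_1=1-\sigma^2$. In the coordinates $x=ry$, $t=t_j+r^2s$ define
\[
F=\frac f{ra},\qquad Q=\frac qa,\qquad P=\frac1a\Big(1-\frac\Theta{\wT}\Big).
\]
Then \eqref{bound} gives $\sup_s\|F(s)\|_H^2+\int_0^1\|Q(s)\|_H^2\,ds\le C_1^2$. By \eqref{rescale-norm} it suffices to prove that
\begin{equation}\label{goal}
F(s_1)-U(s_1)F(0)\to0\quad\text{in }L^2((0,1),\mu)
\end{equation}
along every sequence of admissible pairs with $\delta\to0$. Here $\Lambda$ and $\sigma$ are fixed, while $j$, $B$ and $L$ may vary. We are free to pass to subsequences, and we omit the sequence index. Note that $a\to0$ and $R\to\infty$.
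\medskip

\emph{Step 1: the weak limit.} For $y<R$, \eqref{quadratic} and \eqref{f-eq} become
\begin{equation}\label{rescaled}
|\Theta_GF''-Q|\le aQ^2,\qquad|P-Q|\le aQ^2,\qquad
\frac d{ds}\int F\xi\dm=-\int\Theta_GP\xi''\dm ,
\end{equation}
where $\xi\in C_c^\infty(0,R)$. Hence $|\int(F(s)-F(s'))\xi\dm|\le C_\xi(|s-s'|^{1/2}+a)$. Along a subsequence, $Q\rightharpoonup Q_\infty$ in $L^2(ds;H)$ and $F(s)\rightharpoonup F_\infty(s)$ in $H$ for every $s$. Since $aQ^2\to0$ in $L^1_{\mathrm{loc}}$, we find that $\Theta_GF_\infty''=Q_\infty$ and that $F_\infty\in L^2(ds;V)$ solves \eqref{model}. By uniqueness $F_\infty(s)=U(s)F_\infty(0)$. By Lemma \ref{compact}, $U(s_1)F(0)\to F_\infty(s_1)$ in $L^2((0,1),\mu)$. It remains to prove the same for $F(s_1)$.

Let $I\subset(0,\infty)$ be a compact interval. By \eqref{pointwise},
\begin{equation}\label{small}
a\,(|F|+|F'|)\to0\quad\text{uniformly on }I\times[0,s_1].
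\end{equation}
So \eqref{L1} applies and gives $\|F''(s)\|_{L^1(I)}\le C_I\|Q(s)\|_H$. As in Lemma \ref{compact}, Ehrling's inequality and dominated convergence yield
\begin{equation}\label{strong}
F\to F_\infty\quad\text{in }L^2\big((0,s_1);W^{1,2}(I)\big).
\end{equation}

\emph{Step 2: strong convergence at one time.} By Fatou's lemma there are $s_0\in(0,s_1)$ and a subsequence along which $\|Q(s_0)\|_H$ is bounded. In this step we work at time $s_0$, and constants may depend on that bound. The sequence $F$ is bounded in $W^{2,1}_{\mathrm{loc}}(0,\infty)$, so it converges locally uniformly. We claim that no $L^2$ mass concentrates at $y=0$.

On $(0,1]$ write $F=\ell+F^\sharp+F^\flat$. Here $\ell$ is the tangent line of $F$ at $1$, which is bounded. The other two terms vanish to first order at $1$, and $(F^\sharp)''=Q/\Theta_G$. By \eqref{hardy} and \eqref{rescaled},
\[
\int_0^1y^{-2}(F^\sharp)^2\dm\le C,\qquad
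|F^\flat(y)|\le Ca\int_y^1Q(\xi)^2\,d\xi\le Cay^{1-n}.
\]
On the other hand, \eqref{f-slope} and \eqref{small} give $|F|\le K_r/a$ on $(0,1]$, where $K_r=C(1+|\log r|)$. Consequently
\[
|F|\le C+|F^\sharp|+\min\big(K_r/a,\;Cay^{1-n}\big).
\]
The first two terms do not concentrate at $0$. The squared $L^2(\mu)$ norm of the third is at most
\[
C\Big(\frac{K_r}a\Big)^{1-1/n}a^{1+1/n}\int_0^1y^{-1+1/n}\,dy\le CK_r\,a^{2/n}\le C\delta^{2/n},
\]
because $a=\delta r^\kappa$. This proves the claim. Hence $\int\chi F(s_0)^2\dm\to\int\chi F_\infty(s_0)^2\dm$.
\medskip

\emph{Step 3: strong convergence at time $s_1$.} Lemma \ref{parts} and \eqref{f-eq} give
\[
\frac12\int\chi F^2\dm\,\Big|_{s_0}^{s_1}
=-\int_{s_0}^{s_1}\!\!\int\Big(\chi Q^2+\Theta_GP\,(2\chi'F'+\chi''F)\Big)\dm\,ds .
\]
By \eqref{rescaled} and \eqref{small}, replacing $P$ by $Q$ causes an error that tends to zero. The last term then converges, by \eqref{strong} and weak convergence of $Q$. The integral of $\chi Q^2$ is weakly lower semicontinuous. Comparison with the identity \eqref{lin-energy} for $F_\infty$ shows that
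\[
\limsup\int\chi F(s_1)^2\dm\le\int\chi F_\infty(s_1)^2\dm .
\]
Together with weak convergence this gives strong convergence in $L^2(\chi\,d\mu)$, and \eqref{goal} follows.
\end{proof}

\subsection{Selection of the unstable modes}

\begin{thm}\label{criterion}
Let $\Lambda\ge1$, $\beta>0$ and $\delta\le\delta_1(\Lambda,\beta)$. For any $B$ and $L$ there is a map $\Gamma$ from the set of $(\Lambda,\delta)$-admissible pairs to $H_+$, continuous in the topology of $\HH\times\HH$ and with $\|\Gamma\|_H\le\beta\delta$, such that the following holds. If
\begin{equation}\label{tuning}
\Pi_+(u_0-u_*)=\Gamma(u_*,u_0),
\end{equation}
then the weak flow from $u_0$ concentrates at time $1$.
\end{thm}

\begin{proof}
We may assume that $(2+\|\Pi_-\|)\beta\le\frac12$. By Proposition \ref{split} we can fix $\sigma$ so that $T=\sigma^{-\kappa}T_\sigma$ satisfies
\[
\|T\Pi_-\|\le\beta,\qquad\|T^{-1}\Pi_+\|\le\beta,\qquad C_2\sigma^{1-\kappa}\le\beta,\qquad C_1\sigma^{1-\kappa}\le\tfrac12 .
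\]
Let $\delta_1=\delta_0(\Lambda,\sigma)$. Put $X_j=F_j/a_j$ and $\varepsilon_j=X_{j+1}-TX_j$. Let $\widehat\varepsilon_j$ be the nearest point to $\varepsilon_j$ in the closed $\beta$-ball of $H$, and define
\[
\Gamma(u_*,u_0)=-\delta\sum_{i\ge0}T^{-i-1}\Pi_+\widehat\varepsilon_i .
\]
Each term is continuous, because the weak flow is a contraction and $\wu-u_*$ does not depend on the pair. The series converges uniformly, and $\|\Gamma\|_H\le\delta\beta^2/(1-\beta)\le\beta\delta$.

Assume \eqref{tuning}. We prove \eqref{trapped} for all $j$ by induction. If it holds for $j$, then $\|X_j\|_H\le1$, and $\widehat\varepsilon_i=\varepsilon_i$ for $i\le j$ by Proposition \ref{compare}. Hence
\[
\Pi_+X_{j+1}=-\sum_{i>j}T^{j-i}\Pi_+\widehat\varepsilon_i,\qquad
\Pi_-X_{j+1}=T\Pi_-X_j+\Pi_-\varepsilon_j ,
\]
and so $\|X_{j+1}\|_H\le(2+\|\Pi_-\|)\beta\le\frac12$. Splitting the integral at $x=1$ and using \eqref{bound}, we get
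\[
|f(t_{j+1})|_{r_{j+1}}\le\|F_{j+1}\|_H+\sigma|f(t_{j+1})|_{r_j}
\le\big(\tfrac12+C_1\sigma^{1-\kappa}\big)a_{j+1}\le a_{j+1}.
\]
This completes the induction. In particular $F_j\to0$ in $H$. Since
\[
F_j''(y)=r_j\,u''(r_jy,t_j)-\frac1{yG(y)}\qquad\text{for }y<R/r_j ,
\]
the flow concentrates at time $1$.
\end{proof}

\section{Non-existence of short time solutions}

In this section $C$ denotes constants that depend only on $G$ and on fixed auxiliary functions, unless a dependence is displayed.

\subsection{A family of initial data}

Since $C_c^\infty(0,\infty)$ is dense in $H$ and $\dim H_+<\infty$, there is a linear map $\iota:H_+\to C_c^\infty(0,\infty)$ with $\Pi_+\iota=\mathrm{id}$. Let $\mathbb B\subset H_+$ be the closed ball of radius $2\beta$, where $\beta>0$ is so small that $\int(\iota p)^2\dm\le\frac14$ and $|(\iota p)'|\le1$ for $p\in\mathbb B$. Fix $\chi_0\in C_c^\infty(0,1)$ with integral one.
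\medskip

We assemble $xu_0''$ from blocks. A block depends on $\alpha\ge1$, on small numbers $\delta=1/R$ and $\varrho$, and on a power of two $B\ge2R'$, where $R'=4Re^R$. It is the function $m=1+m_1+m_2+m_3$, where
\begin{align*}
m_1(y)&=\big(1-\chi(y/\varrho)\big)\,\chi(y/2R)\,\big(G(y)^{-1}-1\big),\\
m_2(y)&=-\frac1R\,\chi_0\Big(\frac1R\log\frac y{4R}\Big)\int_0^\infty m_1(\xi)\,\frac{d\xi}\xi,\\
m_3(y)&=\big(1-\chi(y/R')\big)\,\chi(y/B)\,\big(\alpha^{-1}-1\big).
\end{align*}
These terms are supported in $[\varrho,4R]$, $[4R,R']$ and $[R',2B]$. The first inserts the soliton, the second cancels its effect on the slope $u_0'$, and the third inserts a long piece of a cone. We have $\int|m_1|\,d\xi/\xi\le C\log R$. Hence, for small $\delta$,
\[
(C\alpha)^{-1}\le m\le C,\qquad|(y\partial_y)^jm|\le C_j .
\]
Fix $\Lambda=\Lambda(\alpha)$ such that $m$ and $1/G$ take values in $[\Lambda^{-1},\Lambda]$. For $p\in\mathbb B$ put $m^p=m+\delta y(\iota p)''$.

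The parameters are chosen in the following order: first $\delta=\delta(\alpha)$ small, then $\varrho=\varrho(\alpha)$ small, and finally $B$ large. We require that $\delta\le\delta_1(\Lambda,\beta)$, that $m/2\le m^p\le2m$, and that all $\iota p$ are supported in $(2\varrho,R)$. Further requirements, compatible with this order, appear below. The partial integrals $J(y)=\int_y^\infty(m^p-1)\,d\xi/\xi$ satisfy
\begin{equation}\label{partial}
\begin{aligned}
&|J|\le C\log R\ \text{ and }\ J(\varrho)=0&&\text{if }\alpha=1,\\
&J\le0&&\text{if }\alpha\ge2\text{ and }B\text{ is large}.
\end{aligned}
\end{equation}
For the second line, note that only $m_3\le0$ contributes when $y\ge R'$, and that $J(y)\le C\log R-\frac12\log(B/2R')$ when $y\le R'$.
\medskip

For $k\ge1$ take $\alpha_k=1$ in case (i) of Theorem \ref{main1}, and $\alpha_k=k+2$ in case (ii). This determines all $\Lambda_k,\delta_k,R_k,\varrho_k$. The numbers $B_1,B_2,\dots$ are then chosen successively. Define
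\[
x_1=\tfrac14,\qquad\lambda_k=\frac{x_k}{2B_k},\qquad x_{k+1}=\varrho_k\lambda_k .
\]
Fix a function $u^\circ$ on $(0,1)$ with $(u^\circ)''=1/x+(1-\chi(4x))/(1-x)$. For $p=(p_k)\in\mathbb B^{\mathbb N}$ let $u_p\in C^\infty(0,1)$ be equal to $u^\circ$ on $[x_1,1)$ and satisfy
\[
xu_p''(x)=m^{p_k}(x/\lambda_k)\qquad\text{on }[x_{k+1},x_k],
\]
where the block on the right has the $k$-th parameters. This function is bounded, because $0<u_p''\le C/x$ near $0$. It depends on $p$ through the uniformly convergent sum $\sum_k\lambda_k\delta_k(\iota p_k)(x/\lambda_k)$. So $p\mapsto u_p$ is continuous from the product topology to $L^2(\mu)$.

By \eqref{scal}, on $[x_{k+1},x_k]$ we have
\begin{equation}\label{block-bound}
\Theta/x+|\Theta'|+x|S(u_p)|\le C(\alpha_k).
\end{equation}
We take $B_k$ so large that $x_{k+1}\,C(\alpha_{k+1})\le1$. Then $\Theta\le1$, $|\Theta'|\le x^{-1}$ and $|S(u_p)|\le x^{-2}$ on $(0,x_2]$. Since $n=10$, it follows that $u_p\in\DD_1$.

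\subsection{The fixed point argument}

Fix $k$ and $p$. On the interval $(0,L)$ with $L=1/\lambda_k$ put $u_0(y)=\lambda_k^{-1}u_p(\lambda_ky)$. Let $u_*\in\DD_L$ agree with $u_0$ on $[2R_k,L)$ and satisfy $yu_*''=1/G$ on $(0,2R_k]$. Then
\[
u_0-u_*=\delta_k\,\iota p_k+v_k ,
\]
where $v_k$ vanishes for $y\ge2\varrho_k$ and accounts for all the smaller blocks. The functions $u_0$, $u_*$ and $v_k$ depend continuously on $p$ in $\HH$.

\begin{lemma}\label{check}
The parameters can be chosen so that, for all $k$ and $p$, this pair is $(\Lambda_k,\delta_k)$-admissible with $B=B_k$, and $\|\Pi_+v_k\|_H\le\beta\delta_k$.
\end{lemma}

\begin{proof}
Condition (a) holds by construction. In (b), the interval $[2R_k,2B_k]$ contributes at most $C(\alpha_k)\delta_k^4$ by \eqref{block-bound}. This is at most $\delta_k^2/2$ if $\delta(\alpha)$ is small. The rest of the integral equals
\[
\lambda_k^4\,(x_k/2)^{-n-2}\int_{x_k}^1S(u_p)^2\dm .
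\]
Here $x_k$, and a bound for the last integral that is uniform in $p$, are determined by the earlier blocks. So this term is at most $\delta_k^2/2$ if $B_k$ is large.

For (c), note that $|v_k''|\le C/y$, and hence $|v_k|\le C\varrho_k$. Moreover, for $y\le2\varrho_k$,
\[
-v_k'(y)=\int_y^{2\varrho_k}\big(\xi u_0''-1\big)\frac{d\xi}\xi+\int_y^{2\varrho_k}\big(1-G^{-1}\big)\frac{d\xi}\xi\le C\log R_k .
\]
This follows from \eqref{partial} for the smaller blocks, since in case (i) all the $R_k$ coincide. Therefore
\[
\int_0^1e^{-(u_0-u_*)'/2}\dm\le\frac{e^{1/2}}n+R_k^{C}(2\varrho_k)^n,\qquad
|u_0-u_*|_1\le\frac{\delta_k}2+C\varrho_k ,
\]
and $\|\Pi_+v_k\|_H\le C\varrho_k$. The remaining claims hold once $\varrho(\alpha)$ is small in terms of $\delta(\alpha)$.
\end{proof}

\begin{prop}\label{fixed}
There is $p\in\mathbb B^{\mathbb N}$ such that the weak flow from $u_p$ concentrates at time $\lambda_k^2$ for every $k$.
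\end{prop}

\begin{proof}
Let $\Gamma_k(p)$ be the value of the map from Theorem \ref{criterion} at the $k$-th pair. By that theorem and Lemma \ref{check},
\[
p\longmapsto\Big(\delta_k^{-1}\big(\Gamma_k(p)-\Pi_+v_k(p)\big)\Big)_{k\ge1}
\]
maps $\mathbb B^{\mathbb N}$ continuously into itself. This set is compact and convex in the locally convex space $H_+^{\mathbb N}$. By the Schauder--Tychonoff theorem there is a fixed point. At a fixed point, \eqref{tuning} holds for every $k$. We apply Theorem \ref{criterion} and undo the scaling \eqref{scaling}.
\end{proof}

\subsection{Regularity of the data and proof of the main results}

\begin{proof}[Proof of Theorem \ref{main1}]
Take $p$ from Proposition \ref{fixed}. Across each block $u_p'$ changes by at least $\int_1^2(yG)^{-1}dy-2\delta_k$, which is bounded below for small $\delta_k$. Hence $u_p'\to-\infty$ as $x\to0$. Near $x=1$, $u_p''$ is that of the Fubini--Study metric. So the Legendre transform $\Phi$ of the bounded function $u_p$ defines a continuous potential $\varphi_0$ on $\CP^n$, and $\omega_{\varphi_0}$ is a smooth K\"ahler metric away from $o$. It remains to study $\varphi_0$ at $o$. Put $s=|z|^2=e^{u_p'(x)}$, and now write $m=xu_p''$. Regarding $x$ and $\Phi$ as functions of $s$, we have
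\[
s\partial_s\Phi=x,\qquad s\partial_s=m^{-1}x\partial_x .
\]

In case (i), $\log(x/s)=\mathrm{const}+\int_x^{x_1}(m-1)\,d\xi/\xi$ is bounded near $0$ by \eqref{partial}, and $m$ lies between positive constants. So the eigenvalues $x/s$ and $\Theta/s$ of $\omega_{\varphi_0}$ lie between positive constants near $o$. Furthermore $\partial_s\Phi=x/s$ and $s\partial_s^2\Phi=(\Theta-x)/s$ are bounded. Thus the gradient of $\Phi$ in $z$ is $O(|z|)$ and its full real Hessian is bounded. Hence $\varphi_0\in C^{1,1}$.
\medskip

In case (ii) we impose one more largeness condition on $B_k$, which does not depend on $p$. On the $k$-th block, $|s^j\partial_s^jx|\le C(k)\,x$ for $j\le k$. There $m=1/(k+2)$ on $[2R_k'\lambda_k,B_k\lambda_k]$, and the rest of the block has $d\xi/\xi$-measure depending only on $k$. Let $s_k$ be the value of $s$ at $x_k$; it is independent of $p$. For $x\in[x_{k+1},x_k]$,
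\[
\log\frac x{s^k}-\log\frac{x_k}{s_k^k}=\int_x^{x_k}(km-1)\,\frac{d\xi}\xi\le C(k).
\]
Consequently there are constants $A_k$, depending only on $k$, such that on this block
\[
|\partial_s^jx|\le A_k\,x_ks_k^{-k}\,s^{k-j}\qquad(0\le j\le k).
\]
In the same way,
\[
\log\frac{x_{k+1}}{s_{k+1}^{k+1}}-\log\frac{x_k}{s_k^{k+1}}\le C(k)-\frac{\log B_k}{k+2}.
\]
We can therefore choose $B_k$ so large that $A_{k+1}\,x_{k+1}s_{k+1}^{-k-1}\le1$. Then $|\partial_s^jx|\le s^{k-j}$ on the $k$-th block whenever $k\ge\max(j,2)$. So $x(s)$ is smooth up to $s=0$ and vanishes there to infinite order. The same is true of $\partial_s\Phi=x/s$. Hence $\varphi_0$ is smooth, and $\omega_{\varphi_0}=i\partial\bar\partial\Phi$ vanishes to infinite order at $o$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{main2}]
Suppose that $\varphi$ is a smooth Calabi flow on $(0,T)\times\CP^{10}\times Y$ from the pullback of $\varphi_0$. Let $h$ be an element of $U(10)$ or a holomorphic isometry of $Y$. Then $h^*\varphi$ is a smooth Calabi flow from the same potential. The distance $d_2(\varphi(t),h^*\varphi(t))$ is non-increasing and tends to zero as $t\to0$, so it vanishes. Thus $\varphi(t)$ is the pullback of an invariant potential on $\CP^{10}$. Since $Y$ has constant scalar curvature, this potential solves \eqref{calabi} on $\CP^{10}$.

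The corresponding solution of \eqref{flow} takes values in $\DD_1$ and tends to $u_p$ in $L^2(\mu)$ as $t\to0$. By monotonicity of $S$ it agrees on $(0,T)$ with the weak flow from $u_p$. That flow concentrates at time $\lambda_k^2$, and $\lambda_k^2<T$ for large $k$. This contradicts smoothness. Taking $Y=\CP^{\ell}$, $\ell\ge0$, gives every dimension at least ten.
\end{proof}

\end{document}
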